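\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Ac{{\cal A}}
\def\Bc{{\cal B}}
\def\Fc{{\cal F}}
\def\Hc{{\cal H}}
\def\Ic{{\cal I}}
\def\Pc{{\cal P}}
\def\Rb{{\mathbb R}}
\def\Db{{\mathbb D}}
\def\dF{d_{\Fc}}
\def\p{\partial}
\def\ot{\otimes}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\bf A Lefschetz kernel and the invariance of transverse characteristic classes under conjugacy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the secondary classes of a smooth family of foliations, of arbitrary codimension $n$, depend on the topological and measurable type of its members. The class attached to the Todd polynomial of degree $n+1$ is constant along every smooth family of mutually homeomorphic foliations. No regularity is required of the homeomorphisms, either in space or in the parameter. For absolutely continuous conjugacies the same holds for the Godbillon-Vey class, and for bi-Lipschitz conjugacies it holds for all secondary classes. For group actions, the Godbillon-Vey class in any dimension, and all secondary classes in dimensions one and two, are constant along families that are isomorphic in the sense of ergodic theory. The proofs rest on an explicit extension of the Todd form off the diagonal, which gives a Lefschetz vanishing theorem for non-differentiable maps.
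\end{abstract}

\section*{Introduction}

The characteristic classes of a foliation of codimension $n$ come from the Gelfand-Fuks cohomology of formal vector fields~\cite{BH}. Connes and Moscovici~\cite{CM} identified that cohomology with the Hopf cyclic cohomology of a Hopf algebra $\Hc_n$. Moscovici and Rangipour~\cite{MR} made the identification, and the transfer of the classes to holonomy groupoids, explicit on cochains. In each of these descriptions the classes are built from derivatives of the holonomy, so there is no evident reason for them to survive a conjugacy which cannot be differentiated. Whether they do is an old question. The rational Pontryagin classes survive homeomorphisms, by Novikov's theorem. For secondary classes, the theorems of Connes~\cite{C} and of Hurder and Katok~\cite{HK1} show that non-vanishing constrains the measurable dynamics, which suggests that the classes might even be ergodic invariants; see the survey~\cite{Hu}.

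The published invariance results known to us concern codimension one. Raby~\cite{Ra} proved that the Godbillon-Vey class is preserved by $C^1$ conjugacies, and Hurder and Katok~\cite{HK2} extended this to absolutely continuous ones; see also Hilsum~\cite{Hi}. Ghys~\cite{Gh1} showed that topological invariance fails for piecewise smooth foliations. The problem is discussed in~\cite{Gh2} and~\cite[Question 28]{Na2}. In higher codimension the Weil measures of~\cite{HK1} depend only on measurable data, but they account only for the leafwise factor $h_I$ of a class $h_Ic_J$. The curvature factor $c_J$ involves transverse derivatives.

\medskip

In this paper we answer the question for deformations, in every codimension. Let $(\Fc_t)$ be a smooth family of codimension $n$ foliations of a closed manifold. Each invariant polynomial $P$ of degree $n+1$ defines a secondary class $\widehat P(\Fc_t)$ of degree $2n+1$, which in general varies with $t$. We prove the following (Theorems~\ref{main} and~\ref{actions}, Corollary~\ref{constant}).
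\begin{itemize}
\item[(a)] If the $\Fc_t$ are mutually homeomorphic, the class $\widehat{\Td}_{n+1}$ of the Todd polynomial is constant. For $n=1$ it is a multiple of the Godbillon-Vey class, and for $n=2$ a multiple of $h_1c_2$.
\item[(b)] If the homeomorphisms are transversely absolutely continuous, the classes of all the polynomials $c_1^k\Td_{n+1-k}$ are constant. Among them is the Godbillon-Vey class $h_1c_1^n$.
\item[(c)] If they are transversely bi-Lipschitz, all secondary classes, of all degrees, are constant.
\item[(d)] For a family of group actions, the conclusion of (b) holds as soon as the actions are isomorphic as non-singular measurable actions.
\end{itemize}
More precisely, each conjugacy class contains only countably many parameters at which the relevant derivative is non-zero. Thus a family along which one of these classes varies contains continuum many topological, respectively measurable, types.

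These results fall short of full invariance. They do not compare two conjugate foliations that are not joined by such a family. For $n\geq 2$, we also do not know whether (a) holds for polynomials other than the Todd polynomial.

\medskip

The Todd polynomial enters as it does in the holomorphic Lefschetz formula~\cite{AB}, where a map close to the identity and without fixed points forces the Todd genus to vanish. We regard the family as a single foliation of codimension $n+1$. A conjugacy between two nearby members then moves every plaque. We construct a smooth kernel on pairs of nearby plaques which is exact off the diagonal and equals the Todd form on the diagonal. Pulling it back by the conjugacy requires no transverse derivative.

The kernel is a foliated counterpart of the class of the diagonal of Toledo and Tong~\cite{TT}. The appearance of the Todd class as the Jacobian of an exponential map is due to Markarian~\cite{Ma}. The differential we use on pairs of plaques is a form of Kapranov's~\cite{Ka}, which was carried over to foliations in~\cite{LSX}. Our resolution by paths uses a gauge condition familiar from~\cite{Ge}. In codimension one the kernel is essentially a primitive of the Liouville cocycle used by Navas~\cite{Na1}. What is new here is the use of such a kernel on maps with no transverse regularity, and the consequences for secondary classes.

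\medskip

Section~\ref{S1} sets up the notation and recalls the formula for the derivative of a secondary class. Section~\ref{S2} constructs the kernel (Theorem~\ref{kernel}). The Lefschetz vanishing theorem is proved in Section~\ref{S3}, and Section~\ref{S4} applies it to conjugacies. All manifolds, foliations and bundles are $C^\infty$, and repeated indices are summed.

\tableofcontents

\section{Secondary classes in families}\label{S1}

\subsection{Leafwise forms and Bott connections}

Let $\Fc$ be a foliation of codimension $m$ on a manifold $X$, with normal bundle $N$. A {\em distinguished map} is a submersion $x=(x^1,\dots,x^m)$, defined on a foliation chart, whose fibres are the plaques. Let $\Ic\subset\Omega(X)$ be the ideal locally generated by the $dx^k$. The quotient $\Ic^q/\Ic^{q+1}$ is the space $\Omega(\Fc;\Lambda^qN^*)$ of leafwise forms with values in $\Lambda^qN^*$, and $d$ induces on it the leafwise differential $\dF$. Since $\Ic^{m+1}=0$, we have
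\[
\Ic^m=\Omega(\Fc;\Lambda^mN^*),\qquad d=\dF\ \text{ on }\ \Ic^m .
\]

A {\em foliated bundle} is a real or complex vector bundle $E$ with an atlas of {\em flat frames}, whose transition matrices are constant along plaques. The normal bundle is an example, with flat frames $\p/\p x^k$. A {\em Bott connection} is one that has the form $d+\theta_k\,dx^k$ in flat frames. Its curvature satisfies
\begin{equation}\label{curv}
R^E\equiv \dF\theta_k\wedge dx^k \pmod{\Ic^2}.
\end{equation}
We omit the factors $2\pi i$ and write
\[
\sum_i c_i(R)=\det(1+R),\qquad \ch(R)=\tr e^{R},\qquad \Td(R)=\det\frac{R}{1-e^{-R}} .
\]
A subscript denotes a homogeneous component.

Let $P$ be an invariant polynomial of degree $m$ in the curvatures of Bott connections. Then $P(R)$ lies in $\Ic^m$ and depends only on the leading terms~\eqref{curv}. The difference of two Bott connections lies in $\Ic$. By the transgression formula, a change of connections therefore changes $P(R)$ by $\dF\sigma$ for some $\sigma\in\Ic^m$.

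Let $Y\subset X$ be a compact submanifold which is a union of leaves. We call a smooth section of $\Lambda T^*\Fc\ot\Lambda^mN^*$ over $Y$ {\em weakly exact} if it is the limit in $L^1(Y)$ of a sequence $\dF\sigma_j$, where each $\sigma_j$ is Borel and smooth along plaques, and $\sigma_j$ and $\dF\sigma_j$ are bounded. Weakly exact forms make up a vector space. By the previous paragraph, weak exactness of $P(R)$ does not depend on the Bott connections.

\begin{lemma}\label{weak}
Suppose that $X$ is closed and that $\omega\in\Ic^m$ is weakly exact over $X$. Then $\omega\wedge\beta$ is exact for every smooth form $\beta$ whose restriction to the leaves is closed.
\end{lemma}

\begin{proof}
We have $\dF(\sigma_j\wedge\beta)=\dF\sigma_j\wedge\beta$. The form $\sigma_j\wedge\beta$ is divisible by $dx^1\wedge\dots\wedge dx^m$. Integration by parts along plaques and Fubini's theorem show that its leafwise differential is its exterior differential as a current. Hence $\omega\wedge\beta$ is a smooth form which is a limit of exact currents. It is therefore closed, and it pairs to zero with every closed form twisted by the orientation bundle. By Poincar\'e duality it is exact.
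\end{proof}

\subsection{The derivative of a secondary class}\label{S12}

A {\em smooth family} of codimension $n$ foliations consists of a proper submersion $t:X\to T$ onto an open interval, and a foliation $\Fc$ of $X$ of codimension $m=n+1$ whose leaves lie in the fibres $M_t$. We write $\Fc_t$ for the foliation of $M_t$, and identify the spaces $H^\bullet(M_t;\Rb)$ by trivializing the fibration. We use distinguished maps of the form $(x^1,\dots,x^n,t)$.

The normal bundles of the $\Fc_t$ form the foliated subbundle $\nu=\ker dt$ of $N$. A partition of unity gives a Bott connection on $N$ for which $dt$ is parallel. Its curvature is block triangular, so that
\begin{equation}\label{stable}
\Td(R^N)=\Td(R^\nu).
\end{equation}

Let $S_{n+1}$ be the space of invariant polynomials of degree $n+1$ on $\mathfrak{gl}_n(\Rb)$. For $P\in S_{n+1}$ we can write
\[
P(R^\nu)=dt\wedge\dot P ,
\]
and the restriction $\dot P_t$ of $\dot P$ to $M_t$ is a closed $(2n+1)$-form which lies in $\Ic^n$ for the foliation $\Fc_t$. The form $P(R^\nu)$ is weakly exact over $M_t$ if and only if $\dot P_t$ is weakly exact on $(M_t,\Fc_t)$.

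Recall from~\cite{BH} that the secondary classes come from the cohomology of
\[
W_n=\Lambda(h_1,\dots,h_n)\ot\Rb[c_1,\dots,c_n]/(\text{weight}>n),\qquad dh_i=c_i,
\]
when $\nu$ is framed, and from the subalgebra $WO_n$ involving only the odd $h_i$ in general. Here $c_i$ has weight $i$. Let $\omega$ be a cocycle, written with monomials of weight at most $n$ in the $c_i$. In the untruncated algebra,
\[
d\omega=\sum_I P_I\,h_I+(\text{terms of weight}\geq n+2),\qquad P_I\in S_{n+1}.
\]
Given a subspace $\Pc\subset S_{n+1}$, we say that $\omega$ is {\em of type} $\Pc$ if all the $P_I$ belong to $\Pc$.

A Bott connection on $\nu$, together with a metric or a framing, realizes the $c_i$ and $h_i$ as forms on $X$, with $dh_i=c_i\in\Ic^i$. The terms of weight at least $n+2$ then vanish. Cartan's formula for the Lie derivative along $\p/\p t$ gives the variation formula of Heitsch~\cite{He}:
\begin{equation}\label{heitsch}
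\frac{d}{dt}\,[\omega(\Fc_t)]=\sum_I\,[\dot P_{I,t}\wedge h_I].
\end{equation}
The forms $h_I$ are closed along the leaves, so Lemma~\ref{weak} yields the following criterion.

\begin{lemma}\label{criterion}
If $\dot P_t$ is weakly exact for every $P\in\Pc$, then all secondary classes of type $\Pc$ have zero derivative at $t$.
\end{lemma}

Each $P\in S_{n+1}$ equals $d\widehat P$ for a cocycle $\widehat P\in W_n$ of degree $2n+1$. This cocycle can be taken in $WO_n$ when $P$ lies in the ideal generated by the odd $c_i$, which is always so for even $n$. For an unframed family in the remaining case, $\widehat P$ is to be understood as the Cheeger-Simons class~\cite{CS} of a suitable multiple of $P$. In all cases its derivative is given by $[\dot P_t]$.

The subspaces we shall need are
\begin{gather*}
\Pc_{\rm top}=\Rb\,\Td_{n+1},\qquad
\Pc_{\rm ac}=\mathrm{span}\{c_1^k\Td_{n+1-k}\,;\ 0\le k\le n+1\},\\
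\Pc_{\rm Lip}=S_{n+1}.
\end{gather*}
For $n=1$ we have $\Td_2=c_1^2/12$, and for $n=2$ we have $\Td_3=c_1c_2/24$. In particular $\Pc_{\rm ac}=S_{n+1}$ for $n\le2$. The generalized Godbillon-Vey classes $h_1h_Ic_1^n$ are of type $\Pc_{\rm ac}$ for every $n$. For even $n$ the polynomial $\Td_{n+1}$ is divisible by $c_1$, and the classes $h_1h_I\,(\Td_{n+1}/c_1)$ are of type $\Pc_{\rm top}$.

\section{The kernel of the diagonal}\label{S2}

In this section $\Fc$ is any foliation of codimension $m$, and $E$ is a foliated bundle. We work over a relatively compact open set, which we continue to call $X$.

\subsection{Pairs of nearby plaques}

Choose a metric on $N$, and let $U\subset N$ be the open disc bundle of small radius $r$. Choose a smooth map $\Exp:U\to X$ with $\Exp_z(0)=z$, whose differential along $N_z$ at $0$ induces the identity of $N_z$. Given a distinguished map $x$, let $v=(v^k)$ be the fibre coordinates in the flat frame $\p/\p x^k$, and put
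\begin{equation}\label{yy}
y(z,v)=x(\Exp_z v)=x(z)+v+\tfrac12\,\Gamma_z(v,v)+O(|v|^3).
\end{equation}
We take $r$ so small that each $\Exp_z(U_z)$ lies well inside a foliation chart and $y(z,\cdot)$ embeds $U_z$ in $\Rb^m$.

Let $\Ac$ be the graded algebra of leafwise forms on $X$ depending smoothly on $v\in U$. The operator $\dF$ acts on $\Ac$ with the $v^k$ held fixed. This does not depend on the chart, because changes of flat frame are constant along plaques. For $b\in\Ac$ we write $b_k=\p b/\p v^k$ and $b_{kl}=\p^2b/\p v^k\p v^l$, and $b(0)$ for the restriction to the zero section.

There is a unique derivation
\[
D=\dF+\xi^k\frac{\p}{\p v^k},\qquad \xi^k\in\Ac^1,
\]
such that $Dy=0$. It does not depend on the distinguished map, since a change of chart replaces $y$ by a function of $y$. Moreover $D^2=0$, because $D^2$ is a derivation that kills $y$ and the leafwise forms on $X$. Thus $D$ differentiates along a plaque while keeping a second, nearby plaque fixed.

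Choose a Bott connection on $E$. Let $\Pi(z,v)$ be the matrix, in a flat frame, of parallel transport along $\tau\mapsto\Exp_z(\tau v)$, $0\le\tau\le1$. Put
\[
a=\Pi^{-1}D\Pi,\qquad \dv\xi=\xi^k_k .
\]
A change of flat frame replaces $\Pi$ by $\gamma(y)\,\Pi\,\gamma(x)^{-1}$. Hence $a$ is a globally defined element of $\Ac^1\ot\End E$. The form $\dv\xi$ is also globally defined.

We write $\psi^k$ for $dx^k$, regarded as an odd generator of $\Lambda N^*$.

\begin{lemma}\label{structure}
One has $\xi=O(|v|^2)$, $a=O(|v|)$, and
\begin{equation}\label{flat}
\dF\xi+\xi^l\xi_l=0,\qquad Da+a^2=0,\qquad D(\dv\xi)=0 .
\end{equation}
There is a Bott connection on $N$ such that, modulo $\Ic^2$,
\begin{equation}\label{atiyah}
A:=\big(\psi^k\xi^i_{kj}(0)\big)_{i,j}=-R^N,\qquad \psi^ka_k(0)=R^E .
\end{equation}
\end{lemma}

\begin{proof}
The first equation in~\eqref{flat} says $D^2v=0$, and the second follows from the definition of $a$. For the third, take the divergence of the first, and note that $\xi^l_i\xi^i_l=0$ because the $\xi^i_l$ are odd.

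From $Dy=0$ and~\eqref{yy} we get $\xi=-\frac12\dF\Gamma(v,v)+O(|v|^3)$. Under a change of chart $x'=g(x)$, the tensor $\Gamma$ becomes
\[
\Gamma'(g'v,g'v)=g'\,\Gamma(v,v)+g''(v,v).
\]
Hence $v\mapsto dv-\Gamma(dx,v)$ is a globally defined Bott connection on $N$. By~\eqref{curv} its curvature is $-\dF\Gamma^i_{kj}\,\psi^k=\xi^i_{kj}(0)\,\psi^k=-A^i_j$.

Finally $\Pi=1-\theta_kv^k+O(|v|^2)$, so that $a=-\dF\theta_k\,v^k+O(|v|^2)$. This gives the second formula in~\eqref{atiyah}.
\end{proof}

\subsection{A Koszul resolution by paths}

Let $\Bc$ be a copy of the supercommutative algebra $\Ac\ot\Lambda N^*$ in which the fibre variable is called $p$. We equip it with the Koszul differential
\[
\Db=\dF+p^k\frac{\p}{\p\psi^k},\qquad \Db\psi=p,\quad \Db p=0,\quad \Db^2=0 .
\]
Consider in $\Bc$ the differential equation
\begin{equation}\label{ode}
\frac{dw}{d\tau}=p+\psi^k\xi_k(w),\qquad w(0)=0,\qquad 0\le\tau\le1 .
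\end{equation}
Its solution is $w(\tau)=\tau p+(\text{terms of positive degree in }\psi)$, and is found by induction on the degree in $\psi$. Here a smooth function of $w$ is defined by its Taylor expansion at $\tau p$, which is a finite sum. In every term of $w$ the leafwise degree equals the degree in $\psi$, so $w$ is even. The equation is covariant under changes of flat frame, so $w$ is globally defined.

\begin{lemma}\label{path}
The path $w$ satisfies $\Db w=\xi(w)$.
\end{lemma}

\begin{proof}
Put $e=\Db w-\xi(w)$. Then $e(0)=0$. Differentiating the first equation in~\eqref{flat} gives $\dF\xi_k+\xi^l\xi_{kl}=-\xi^l_k\xi_l$. Hence
\[
\Db\big(\xi_k(w)\big)=\dF\xi_k+(\Db w^l)\,\xi_{kl}=-\xi^l_k\xi_l+e^l\xi_{kl},
\]
where the coefficients are evaluated at $w$. It follows that
\begin{align*}
\frac{de}{d\tau}&=\Db\big(\psi^k\xi_k(w)\big)-\frac{dw^l}{d\tau}\,\xi_l\\
&=p^k\xi_k+\psi^k\xi^l_k\xi_l-\psi^ke^l\xi_{kl}-\big(p^l+\psi^k\xi^l_k\big)\xi_l=-\psi^ke^l\xi_{kl}.
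\end{align*}
This equation is linear and homogeneous, so $e=0$.
\end{proof}

The substitution $v\mapsto w(1)$, $\psi\mapsto\psi$ is an isomorphism $\Ac\ot\Lambda N^*\to\Bc$, since it is the identity modulo the nilpotent ideal generated by the $\psi^k$. We use it to identify the two algebras. From now on $p=p(v,\psi)$ is regarded as a function of $v$ and $\psi$, and partial derivatives refer to these variables. Extend $D$ by $D\psi=0$. Lemma~\ref{path} then says that
\begin{equation}\label{DD}
\Db=D+p^k\frac{\p}{\p\psi^k}.
\end{equation}
Since $\xi_k(0)=0$, the solution of~\eqref{ode} for $p=0$ is $w=0$. Restriction to $v=0$ is therefore the same as restriction to $p=0$.

\begin{lemma}\label{jacobian}
The Jacobian $J=\det(\p p^i/\p v^j)$ satisfies
\[
\Db J=-\Big(\dv\xi+\frac{\p p^k}{\p\psi^k}\Big)J,\qquad J(0)=\det\frac{A}{e^A-1}.
\]
\end{lemma}

\begin{proof}
Let $C^i_j=\p p^i/\p v^j$. This is an invertible matrix with even entries. Differentiating $\Db p^i=0$ with respect to $v^j$ and using~\eqref{DD}, we get
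\[
\Db C^i_j=-\xi^l_j\,C^i_l-C^k_j\,\frac{\p p^i}{\p\psi^k}.
\]
The first formula follows from $\Db J=J\tr(C^{-1}\Db C)$.

The linearization of~\eqref{ode} at $p=0$ is $dW/d\tau=1+AW$, $W(0)=0$. Hence $C(0)^{-1}=W(1)=(e^A-1)/A$.
\end{proof}

\begin{lemma}\label{transport}
Let $b\in\Ac^1\ot\End E$ satisfy $Db+b^2=0$ and $b(0)=0$. Then there is an even element $H\in\Bc\ot\End E$, in whose terms the leafwise degree equals the degree in $\psi$, such that
\[
\Db H=-bH,\qquad H|_{v=0}=\exp\big(-\psi^kb_k(0)\big).
\]
\end{lemma}

\begin{proof}
Put $B(\tau)=\psi^kb_k(w(\tau))$. Let $H_\tau$ be the solution of $dH_\tau/d\tau=-BH_\tau$ with $H_0=1$, and take $H=H_1$. On the zero section $B$ is constant, which gives the second formula.

Differentiating $Db+b^2=0$ with respect to $v^k$ gives
\[
\dF b_k+\xi^lb_{kl}=-\xi^l_kb_l-b_kb-bb_k .
\]
Together with Lemma~\ref{path} and~\eqref{ode}, this yields
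\[
\Db B=\frac{d}{d\tau}\,b(w)+B\,b(w)-b(w)\,B .
\]
Now put $e=\Db H_\tau+b(w)H_\tau$. Then $e(0)=0$, and
\[
\frac{de}{d\tau}=-(\Db B)H_\tau-B\,\Db H_\tau+\Big(\frac{d}{d\tau}b(w)\Big)H_\tau-b(w)BH_\tau=-Be .
\]
Hence $e=0$.
\end{proof}

\subsection{The kernel}

For $u\in\Bc\ot\End E$, let $\langle u\rangle$ denote the component of top degree $m$ in $\psi$. It belongs to $\Ac\ot\Lambda^mN^*\ot\End E$.

\begin{theorem}\label{kernel}
There are smooth forms $K$ on $U$ and $\Theta$ on the complement of the zero section, of leafwise degrees $m$ and $m-1$ respectively and with values in $\Lambda^mN^*\ot\End E$, such that
\begin{align}
K&=(D+a)\,\Theta\qquad\text{off the zero section},\label{off}\\
\tr K(0)&=(-1)^m\big[\Td(R^N)\ch(R^E)\big]_m .\label{on}
\end{align}
\end{theorem}

\begin{proof}
By Lemma~\ref{structure}, the form $b=a-\dv\xi$ satisfies the hypotheses of Lemma~\ref{transport}. Let $H$ be the resulting element, and put
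\[
G=JH,\qquad K=\langle G\rangle .
\]
Lemmas~\ref{jacobian} and~\ref{transport}, together with~\eqref{atiyah}, give
\[
G(0)=\det\Big(\frac{A}{e^A-1}\Big)\,e^{\tr A}\,e^{-R^E}=\Td(-R^N)\,e^{-R^E}.
\]
This proves~\eqref{on}.

The same two lemmas give $\Db G=-(a+\p p^k/\p\psi^k)\,G$. For a scalar element $u$ we obtain, using~\eqref{DD},
\[
(D+a)(Gu)=G\,\Db u-\frac{\p}{\p\psi^k}\big(p^kGu\big).
\]
The last term has no component of top degree in $\psi$. Therefore
\begin{equation}\label{chain}
(D+a)\langle Gu\rangle=\langle G\,\Db u\rangle .
\end{equation}

Off the zero section the scalar product $(p,p)$ is invertible, and we can put $\alpha=(p,\psi)/(p,p)$. The element $\Db\alpha$ is $\Db$-closed, and it equals $1$ plus a nilpotent term. Hence $u=\alpha/\Db\alpha$ satisfies $\Db u=1$. By~\eqref{chain}, the form $\Theta=\langle Gu\rangle$ satisfies~\eqref{off}.
\end{proof}

\begin{remark}
{\rm For $m=1$ and trivial $E$ one finds $p=v-\psi\,\xi/v$ and $H=1+\psi\,\xi'/v$, where the prime denotes $\p/\p v$. Then $K=\psi\,\xi/v^2=D(\psi/v)$. So $K$ is the leafwise differential of the Cauchy kernel, which is smooth across the diagonal.}
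\end{remark}

\section{A Lefschetz vanishing theorem}\label{S3}

\subsection{Displacements}

Let $Y\subset X$ be a compact submanifold which is a union of leaves. The following notion records what we need from a map that moves plaques to plaques. It imposes no transverse regularity beyond measurability.

A {\em displacement} of $Y$ consists of a Borel set $\Sigma\subset Y$, a section $v:\Sigma\to U$, and a section $\Phi$ of $\End E$ over $\Sigma$, with the following local description. Near each point of $Y$ there are Borel functions $\bar g$ and $\varphi$ of the transverse coordinate, with values in $\Rb^m\cup\{\infty\}$ and in matrices respectively. A point $z$ belongs to $\Sigma$ exactly when $\bar g(x(z))\in y(z,U_z)$, and in that case
\begin{equation}\label{disp}
y(z,v(z))=\bar g(x(z)),\qquad \Phi(z)=\varphi(x(z))\,\Pi(z,v(z)).
\end{equation}
Thus $\bar g$ sends the plaque of $z$ to a nearby plaque, and $\varphi$ maps the fibre of $E$ at that plaque back to the fibre at $z$.

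\begin{lemma}\label{pull}
Let $\omega$ be a smooth section of $\Ac\ot\Lambda^mN^*\ot\End E$ supported in $\{|v|\le r/2\}$. Then $\tr(\Phi\,v^*\omega)$, extended by zero outside $\Sigma$, is smooth along each plaque, and
\[
\dF\tr(\Phi\,v^*\omega)=\tr\big(\Phi\,v^*(D+a)\omega\big).
\]
\end{lemma}

\begin{proof}
Along a plaque, $\bar g(x(z))$ and $\varphi(x(z))$ are constant. By the implicit function theorem, $\Sigma$ meets the plaque in an open set, on which $v$ and $\Phi$ are smooth. The subset where $|v|\le r/2$ is locally closed up within $\Sigma$: a limit of such points along the plaque again lies in $\Sigma$, by continuity of $y$. So the extension by zero is smooth along the plaque.

Differentiating~\eqref{disp} along the plaque gives $\dF v=v^*\xi$ and $\dF\Phi=\Phi\,v^*a$. The formula follows.
\end{proof}

\subsection{Vanishing of the Todd form}

\begin{theorem}\label{lefschetz}
Let $(\Sigma_j,v_j,\Phi_j)$ be a sequence of displacements of $Y$ such that:
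\begin{itemize}
\item[\rm(1)] $\inf_{\Sigma_j}|v_j|>0$ for each $j$;
\item[\rm(2)] the $\Phi_j$ are uniformly bounded;
\item[\rm(3)] for almost every $z\in Y$, one has $z\in\Sigma_j$ for large $j$, $v_j(z)\to0$ and $\Phi_j(z)\to1$.
\end{itemize}
Then $\big[\Td(R^N)\ch(R^E)\big]_m$ is weakly exact over $Y$.
\end{theorem}

\begin{proof}
Choose a smooth function $\chi$ on $U$ which equals $1$ near the zero section and vanishes for $|v|\ge r/2$. By~\eqref{off}, the form $K'=(D+a)(\chi\Theta)$ equals $K$ near the zero section. It therefore extends smoothly to $U$, and it is bounded over $Y$. Put
\[
\sigma_j=\tr\big(\Phi_j\,v_j^*(\chi\Theta)\big).
\]
By (1), the section $v_j$ avoids a neighbourhood of the singular set of $\Theta$. Hence $\sigma_j$ is bounded, and Lemma~\ref{pull} applies to give
\[
\dF\sigma_j=\tr(\Phi_j\,v_j^*K').
\]
These forms are uniformly bounded by (2), and by (3) they converge almost everywhere to $\tr K(0)$. They therefore converge in $L^1(Y)$, and the theorem follows from~\eqref{on}.
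\end{proof}

The primitives $\sigma_j$ are in general not uniformly bounded, and no estimate on them is needed. In particular the rate at which $v_j$ tends to zero plays no role.

Continuous maps give displacements as follows. Let $g_j:Y\to X$ be continuous maps which send leaves into leaves and converge uniformly to the inclusion. A leaf meets a chart in countably many plaques, so $x\circ g_j$ is constant on plaques and defines a local map $\bar g_j$. For large $j$, the first equation in~\eqref{disp} then defines a continuous section $v_j$ on all of $Y$, and $v_j\to0$ uniformly. If $g_j$ moves every point off its plaque, then $v_j$ has no zeros, and condition (1) holds by compactness.

Taking $Y=X$ and $E$ trivial, we obtain a first consequence.

\begin{corollary}
Let $\Fc$ be a codimension $n$ foliation of a closed manifold. Suppose that the identity is a uniform limit of continuous maps which send leaves into leaves and move every point off its plaque. Then the secondary class $h_1\Td_n$ vanishes, and so does the component of degree $2n$ of the real $\widehat A$-class of the normal bundle.
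\end{corollary}

\begin{proof}
Apply Theorem~\ref{lefschetz}, and then Lemma~\ref{weak} with $\beta=h_1$ and with $\beta=1$. Since $\Td=e^{c_1/2}\widehat A$ and $c_1$ is exact, $\Td_n$ is cohomologous to $\widehat A_n$.
\end{proof}

\section{Invariance under conjugacy}\label{S4}

We return to a smooth family $t:X\to T$ as in \S\ref{S12}, so that $m=n+1$.

\subsection{Homeomorphisms}

A {\em topological conjugacy} is a homeomorphism $f$ that sends leaves onto leaves. It induces local homeomorphisms $\bar f$ of transversals. We call $f$ {\em transversely absolutely continuous} if the maps $\bar f$ and their inverses preserve sets of Lebesgue measure zero. The Jacobian of $\bar f$ then means its Radon-Nikodym derivative. We call $f$ {\em transversely bi-Lipschitz} if the $\bar f$ are locally bi-Lipschitz.

\begin{proposition}\label{infinitesimal}
Let $t_j\to t$ with $t_j\neq t$. Let $g_j:M_t\to M_{t_j}$ be continuous maps which send leaves into leaves and converge uniformly to the inclusion of $M_t$ in $X$.
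\begin{itemize}
\item[\rm(i)] The form $\dot P_t$ is weakly exact for $P\in\Pc_{\rm top}$.
\item[\rm(ii)] If the $g_j$ are transversely absolutely continuous conjugacies whose transverse Jacobians tend to $1$ almost everywhere, the same holds for $P\in\Pc_{\rm ac}$.
\item[\rm(iii)] If the $g_j$ are transversely bi-Lipschitz conjugacies with uniform constants, whose transverse derivatives tend to the identity almost everywhere, the same holds for $P\in\Pc_{\rm Lip}$.
\end{itemize}
\end{proposition}

\begin{proof}
Take $Y=M_t$. Since $t_j\neq t$, the map $g_j$ moves every point off its plaque. As explained after Theorem~\ref{lefschetz}, we obtain nowhere vanishing continuous sections $v_j$ that tend uniformly to zero. It remains to choose $E$ and the maps $\varphi_j$ in~\eqref{disp}. In each case we use~\eqref{stable}, and give $E$ a connection induced from $\nu$.

(i) Take $E$ trivial and $\varphi_j=1$. Theorem~\ref{lefschetz} shows that $\Td_{n+1}(R^\nu)$ is weakly exact over $M_t$.

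(ii) For $s\in i\Rb$, take $E=|\Lambda^n\nu^*|^s$, the line bundle of transverse $s$-densities. Let $\varphi_j$ be the $s$-th power of the transverse Jacobian of $g_j$. By the chain rule these local functions are compatible with changes of chart, off a null union of leaves which we remove from $\Sigma_j$. Since $|\varphi_j|=1$, the hypotheses of Theorem~\ref{lefschetz} hold. The curvature of $E$ is $-sc_1$, so
\[
\big[\Td(R^\nu)\,e^{-sc_1}\big]_{n+1}=\sum_{k=0}^{n+1}\frac{(-s)^k}{k!}\,c_1^k\,\Td_{n+1-k}(R^\nu)
\]
is weakly exact over $M_t$ for every $s\in i\Rb$. Hence so is each coefficient of this polynomial in $s$.

(iii) Take for $E$ a tensor product of exterior powers of $\nu$. Let $\varphi_j$ be induced by the inverse of the transverse derivative of $g_j$, which exists almost everywhere. Again Theorem~\ref{lefschetz} applies. In terms of the Chern roots $\lambda_i$ of $\nu$, the Chern characters of these bundles span the symmetric polynomials in the $e^{\lambda_i}$. These are dense in the ring of symmetric formal power series, in which $\Td$ is invertible. The polynomials $[\Td\cdot\ch(E)]_{n+1}$ therefore span $S_{n+1}$.
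\end{proof}

A separability argument removes the convergence hypotheses.

\begin{theorem}\label{main}
Let $(\Fc_t)_{t\in T}$ be a smooth family of codimension $n$ foliations of a closed manifold. Let $S\subset T$ be a set of parameters whose foliations are pairwise conjugate by homeomorphisms that are
\begin{itemize}
\item[\rm(i)] arbitrary,
\item[\rm(ii)] transversely absolutely continuous, or
\item[\rm(iii)] transversely bi-Lipschitz.
\end{itemize}
Then, at all but countably many points of $S$, the derivative of every secondary class of type $\Pc_{\rm top}$, $\Pc_{\rm ac}$ or $\Pc_{\rm Lip}$, respectively, is zero.
\end{theorem}

\begin{proof}
Fix one member $(M_*,\Fc_*)$ of the family with parameter in $S$. For each $t\in S$ choose, in an arbitrary way, a conjugacy $f_t:M_*\to M_t$ of the given kind.

(i) The pairs $(t,f_t)$ form a subset of the separable metrizable space $T\times C(M_*,X)$, where $C(M_*,X)$ carries the uniform topology. Such a subset has only countably many isolated points. If $(t,f_t)$ is not isolated, there are $t_j\in S\setminus\{t\}$ with $t_j\to t$ and $f_{t_j}\to f_t$ uniformly. The maps $g_j=f_{t_j}f_t^{-1}$ then converge uniformly to the inclusion of $M_t$. We conclude by Proposition~\ref{infinitesimal}(i) and Lemma~\ref{criterion}.

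(ii) Fix a metric on $\nu$. The transverse Jacobian of $f_t$ is then a positive Borel function $j_t$ on $M_*$. Measurable functions, with convergence in measure, form a separable metrizable space, so we can apply the same argument to the triples $(t,f_t,j_t)$. At a non-isolated point we may assume, after passing to a subsequence, that $j_{t_j}\to j_t$ almost everywhere.

In charts, $j_t$ is the Jacobian of $\bar f_t$ times a continuous positive function of $(z,f_t(z))$. Hence the Jacobians of the $\bar f_{t_j}$ converge to that of $\bar f_t$ almost everywhere on the transversal. Since $\bar f_t$ preserves null sets, the chain rule shows that the Jacobians of $\bar g_j=\bar f_{t_j}\bar f_t^{-1}$ tend to $1$ almost everywhere. Proposition~\ref{infinitesimal}(ii) applies.

(iii) Split $S$ into countably many subsets, on each of which the transverse bi-Lipschitz constants of the $f_t$ are bounded. Embed $\nu$ in a trivial bundle. The transverse derivative of $f_t$ then becomes a matrix-valued Borel function on $M_*$. Argue as in (ii) on each subset, with this function in place of $j_t$, and apply Proposition~\ref{infinitesimal}(iii).
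\end{proof}

\begin{corollary}\label{constant}
Suppose that the foliations of a smooth family fall into fewer than continuum many conjugacy classes, in one of the three senses above. Then all secondary classes of the corresponding type are constant. In particular, $\widehat{\Td}_{n+1}$ is constant along every smooth family of mutually homeomorphic foliations.
\end{corollary}

\begin{proof}
The derivative of a secondary class is continuous in $t$, so the set where it is non-zero is open. By Theorem~\ref{main}, this set meets each conjugacy class in a countable set. Its cardinality is therefore less than that of the continuum, and so it is empty.
\end{proof}

\subsection{Measurable conjugacies of group actions}

Let $B$ and $V$ be closed manifolds, with $\dim V=n$, and let $\Lambda=\pi_1(B)$. A smooth family $(\rho_t)_{t\in T}$ of actions of $\Lambda$ on $V$ defines, by suspension, a smooth family of foliations on
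\[
X=(\widetilde B\times V\times T)/\Lambda .
\]
The actions $\rho_s$ and $\rho_t$ are {\em measurably conjugate} if there is a Borel automorphism $f$ of $V$, preserving the Lebesgue measure class, such that $f\rho_s(\gamma)=\rho_t(\gamma)f$ almost everywhere for all $\gamma\in\Lambda$. No continuity is assumed.

\begin{theorem}\label{actions}
Let $S\subset T$ be a set of parameters whose actions are pairwise measurably conjugate. Then, at all but countably many points of $S$, every secondary class of type $\Pc_{\rm ac}$ of the suspension has zero derivative.

Consequently these classes are constant if the family contains fewer than continuum many measurable conjugacy classes. This applies to the generalized Godbillon-Vey classes for every $n$, and to all secondary classes when $n\le2$.
\end{theorem}

\begin{proof}
Choose conjugacies $f_t$ from a fixed action to $\rho_t$, for $t\in S$, and let $j_t$ be the Radon-Nikodym derivative of $f_t$. Give the pairs $(f_t,j_t)$ the topology of convergence in measure. As in the proof of Theorem~\ref{main}, for all but countably many $t\in S$ there are $t_j\to t$, $t_j\neq t$, such that the maps $g_j=f_{t_j}f_t^{-1}$ tend to the identity, and their Jacobians to $1$, almost everywhere on $V$.

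Each $g_j$ conjugates $\rho_t$ to $\rho_{t_j}$. Off a null union of leaves it therefore induces a Borel map $M_t\to M_{t_j}$ over $B$, which we also denote by $g_j$. Identify $N$ with the tangent bundle along the fibres of $X\to B$, and take for $\Exp$ a fibrewise exponential map. Put
\[
\Sigma_j=\{z\in M_t\,;\ g_j(z)\in\Exp_z(U_z)\},\qquad v_j(z)=\Exp_z^{-1}g_j(z).
\]
In a flat local trivialization, $g_j$ depends only on the transverse coordinate. Thus $v_j$ has the local form~\eqref{disp}, with $\bar g_j=\infty$ where the image leaves the chart or is undefined.

Take $E=|\Lambda^n\nu^*|^s$ with $s\in i\Rb$, and let $\varphi_j$ be the $s$-th power of the Jacobian. Since $t$ is a smooth function on $X$, we have $|v_j|\ge c\,|t_j-t|$ for some $c>0$. This is condition (1) of Theorem~\ref{lefschetz}, and conditions (2) and (3) hold by construction. The rest of the argument is that of Proposition~\ref{infinitesimal}(ii), Lemma~\ref{criterion} and Corollary~\ref{constant}.
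\end{proof}

\subsection{Concluding remarks}

\begin{remark}
{\rm The class $\widehat{\Td}_{n+1}$ does vary, in every codimension, so the results above are not vacuous. For $n=1$ and $n=2$ this follows from the examples of Thurston~\cite{Th} and Rasmussen~\cite{Ras}, in which $h_1c_1$ and $h_1c_2$ vary.

To pass from $n$ to $n+2$, multiply a family by a fixed codimension two foliation whose normal bundle $N'$ has $p_1(N')\neq0$. A flat surface bundle over a surface with non-zero signature~\cite{KM} will do. Bott vanishing on the two factors gives
\[
\Td_{n+3}(\nu\oplus N')=\Td_{n+1}(\nu)\,\Td_2(N'),
\]
and $\Td_2(N')$ represents a non-zero multiple of $p_1(N')$.}
\end{remark}

\begin{remark}
{\rm Proposition~\ref{infinitesimal}(i) does not require the $g_j$ to be invertible, so it applies to semi-conjugacies as well.

The three spaces $\Pc_{\rm top}\subset\Pc_{\rm ac}\subset\Pc_{\rm Lip}$ reflect the bundles that the three kinds of conjugacy can carry along. A homeomorphism acts on functions, an absolutely continuous map also acts on densities, and a Lipschitz map acts on all tensors. Whether the first two spaces are the largest possible remains to be decided. The first undecided case is the Godbillon-Vey class $h_1c_1^2$ along a family of mutually homeomorphic foliations of codimension two.}
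\end{remark}

\end{document}
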